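# A KAM theorem for bounded perturbations with a necessary and sufficient condition on the normal frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We determine the normal frequencies of power growth for which invariant tori of dimension $n\ge2$ survive all small, smooth, bounded Hamiltonian perturbations. They are exactly those with Bourgain's separation property. Under this property we prove a KAM theorem without second Melnikov conditions, symmetry or analyticity. When it fails, an arbitrarily small perturbation makes every orbit unbounded for almost every parameter. An analytic version of the construction shows that Yuan's KAM theorem for equations of higher dimension needs an additional hypothesis.*

## 1. Introduction and main results

Our model is the nonlinear Schrödinger (NLS) equation on a flat $d$-dimensional torus,
$$-iu_t=-\Delta u+M_\sigma u+\epsilon\,\partial_{\bar u}G(\theta,u,\bar u),\tag{1.1}$$
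where $M_\sigma$ is a Fourier multiplier. With $n$ modes written in action-angle variables, its Hamiltonian becomes
$$H=(\xi,y)+\sum_j\Omega_j|z_j|^2+R(x,y,z;\xi).\tag{1.2}$$
The perturbation is *bounded*: its vector field maps a Sobolev space to itself and gains no derivative. We ask for which sequences $\Omega_j$ the torus $\{y=0,z=0\}$ persists, for most $\xi$, under all small perturbations of this kind.

Kuksin [K] and Pöschel [P] proved persistence when the frequencies are simple and their gaps grow polynomially. They use the second Melnikov conditions, that is, lower bounds for $(k,\omega)+\Omega_j-\Omega_{j'}$. Bourgain [Bo1] removed these conditions for finitely many normal modes. In [Bo2, Bo3] he treated (1.1) in higher dimension, using the fact that the points $(|j|^2,j)$ form no long chains. This *separation property*, or a variant of it, also underlies the work of Eliasson and Kuksin [E-K], Berti and Bolle [B-B1], Berti, Corsi and Procesi [B-C-P], and Berti and Maspero [B-M]. In all of these it is used as a sufficient condition.

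Yuan [Y, Theorem 2.1] stated a theorem with no such hypothesis. It assumes $\Omega_j\ge c\langle j\rangle^\kappa$, polynomially bounded multiplicities, and a bounded analytic $R$ satisfying
$$R(-x,y,z,\bar z)=R(x,y,\bar z,z).\tag{1.3}$$
We find the optimal form of that statement.

**Main result.** *Let $n\ge 2$ and $\Omega_j\asymp\langle j\rangle^\kappa$. The KAM theorem holds for all sufficiently smooth, small, bounded perturbations if and only if the frequencies have the separation property.*

The two implications are Theorems 2.1 and 2.2. They cover general bounded perturbations and also those that are local in space. The main novelty is the necessity, for which we know of no earlier result. The sufficiency adapts known methods to an autonomous setting in which nothing beyond growth and separation is assumed of the frequencies.

Theorem 2.3 gives analytic counterexamples satisfying (1.3) whenever the multiplicities are unbounded. Thus [Y, Theorem 2.1] is false as stated for $n\ge2$. The gap in its proof is the use of (6.28) there for the product $BF^z$. By (5.45) there, $F^z$ is controlled only on a strip of width $4/K$, where truncation at order $K$ gains nothing. All references to [Y] are to the 2006 preprint.

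We do not claim necessity for $n=1$. In the analytic class we obtain a necessary condition and a sufficient one, which do not coincide.

The proof of sufficiency uses the radial variation of eigenvalues, as in [Y], the symplectic coordinates of [B-B2], and the multiscale scheme of [Bo3, B-B1], recast as a weighted a priori estimate.

For necessity we construct invariant subbundles with non-zero Chern number. This is the mechanism of topological pumping [T, M-R-H, C-M-C], and the spectral effect of a non-zero degree or index is known from [F, A-B-J]. The difficulty is to produce such bundles for almost all $\xi$, from prescribed $\Omega_j$, by a perturbation which is small together with its derivative in $\xi$.

The theorems are stated in §2 and applied in §3. Sections 4–6 prove Theorem 2.1. Section 7 and the Appendix prove Theorems 2.2 and 2.3.

## 2. A KAM theorem and its converse

*2.1. Notation.* Fix $\mathcal J\subset\mathbb Z^d$ and $p\ge0$. Let $\ell^p$ be the space of complex sequences with $\|z\|_p^2=\sum_{j\in\mathcal J}\langle j\rangle^{2p}|z_j|^2<\infty$. On $\mathbb R^k$ and $\mathbb Z^k$ we use the maximum norm. Put
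$$\langle z,z'\rangle=2\,\mathrm{Re}\sum z_j\bar z_j',\qquad \Omega=\mathrm{diag}(\Omega_j),\qquad \partial_\omega=(\omega,\partial).$$
The parameter $\xi$ ranges over a compact box $\mathcal O\subset(0,\infty)^n$. The equations of (1.2) are
$$\dot x=\partial_yH,\qquad \dot y=-\partial_xH,\qquad \dot z=i\,\partial_{\bar z}H .$$

Each mode carries a *momentum* $m_j\in\mathbb Z^D$, where $D\ge0$. For $a\in\mathbb T^D$ let $(\mathcal T_az)_j=e^{i(m_j,a)}z_j$. The case $D=0$ imposes no locality and is the setting of [Y]. For $m_j=j$, the operator $\mathcal T_a$ is translation in space.

*2.2. Statement of the theorems.*

**Assumption A** *(Growth).* For some $c,\kappa>0$, $\ c^{-1}\langle j\rangle^\kappa\le\Omega_j\le c\langle j\rangle^\kappa$.

**Assumption B** *(Regularity).* The real function $\tilde R=R(x,y,\mathcal T_{-a}z;\xi)$ and the $\ell^p$-valued map $\partial_{\bar z}\tilde R$ are $C^S$ in $(a,x,y,z)$ for $|y|<1$, $\|z\|_p<1$. Their derivatives of order $\le S$ are bounded and Lipschitz in $\xi$. The least common bound for these suprema and Lipschitz constants is denoted by $\|R\|_S$.

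An *$A$-chain* is a sequence of distinct modes in which consecutive terms $j,j'$ satisfy
$$|\Omega_j-\Omega_{j'}|+|m_j-m_{j'}|\le A.\tag{2.1}$$

**Assumption C** *(Separation).* There is $C_0$ such that, for every $A\ge2$, every $A$-chain has at most $A^{C_0}$ terms.

A non-degenerate tangential frequency map can be taken locally as the parameter. A small Lipschitz dependence of $\Omega_j$ on $\xi$ can be included in $R$.

**Theorem 2.1.** *Let $n\ge1$ and let Assumptions A and C hold. For every $l\ge1$ there are $S,\beta,C,\epsilon_*>0$ with the following property. If $\|R\|_S\le\epsilon\le\epsilon_*$, there is a Borel set $\mathcal O_\epsilon\subset\mathcal O$ with $\mathrm{Meas}(\mathcal O\setminus\mathcal O_\epsilon)\le C\epsilon^{1/\beta}$. On it there are Lipschitz families of frequencies $\omega_*(\xi)$ and of embeddings $\Phi(\cdot;\xi)$ of $\mathbb T^n$ such that $t\mapsto\Phi(\varphi+\omega_*t;\xi)$ is a solution for every $\varphi$, and*
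$$\|\Phi-\Phi_0\|_{C^l}+|\omega_*-\xi|\le C\epsilon^{1/2},\qquad \Phi_0(\varphi)=(\varphi,0,0).$$
*If all the norms $\|R\|_{S'}$ are finite, the embeddings are $C^\infty$.*

The counterexamples have the form
$$R=\tfrac12\langle B(x;\xi)z,z\rangle+\langle f(x),z\rangle,\qquad B\ \text{Hermitian}.\tag{2.2}$$

**Theorem 2.2.** *Let $n\ge2$. Suppose that Assumption A holds and Assumption C fails. For all $S$ and $\epsilon>0$ there is $R$ of the form (2.2), with $\|R\|_S\le\epsilon$ and all $\|R\|_{S'}$ finite, such that for almost every $\xi\in\mathcal O$ every solution satisfies $\sup_{t\ge0}\|z(t)\|_0=\infty$.*

**Theorem 2.3.** *Let $n\ge2$, let Assumption A hold, and suppose $\sup_E\#\{j:|\Omega_j-E|\le1\}=\infty$. For all $s,\epsilon>0$ there is $R$ of the form (2.2) such that:*

1. *$R$ involves finitely many modes, is a trigonometric polynomial in $x$ and a polynomial in $\xi$, and satisfies (1.3);*
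2. *$B$, $\partial_\xi B$ and $f$ have norm at most $\epsilon$, with respect to $\ell^p$, for $|\mathrm{Im}\,x|<s$ and $\xi\in\mathcal O$;*
3. *for $\xi$ outside a set of measure $\epsilon$, no solution stays in $\{\|z\|_0\le1\}$ for all $t\ge0$.*

## 3. Application to partial differential equations

*3.1. The NLS equation.* On a flat torus the eigenvalues of $-\Delta$ are $Q(j)$, $j\in\mathbb Z^d$, for a positive definite quadratic form $Q$. Let $G$ be real and smooth. Let $M_\sigma$ have an arbitrary bounded real symbol with $Q(j)+\sigma_j>0$. Choose distinct modes $e_1,\dots,e_n$ and take $\xi_\alpha=Q(e_\alpha)+\sigma_{e_\alpha}$ as parameters.

**Theorem 3.1.** *For small $\epsilon$, and $\xi$ outside a set of measure $O(\epsilon^{1/\beta})$, equation (1.1) has an $n$-dimensional invariant torus filled with quasi-periodic solutions.*

*Proof.* Take an integer $p>d/2$, $m_j=j$ and
$$u=\sum_\alpha\sqrt{2+y_\alpha}\,e^{ix_\alpha+i(e_\alpha,\theta)}+\sum_{j\ne e_1,\dots,e_n}z_je^{i(j,\theta)}.$$
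In $\tilde R=\epsilon\int G\,d\theta$, the substitution $\theta\to\theta+a$ moves $a$ from $z$ to smooth coefficients. Hence $\|R\|_S=O(\epsilon)$ for every $S$.

By [B-M, §2], a chain of distinct points $(Q(j),j)$ with steps at most $A$, $A\ge2$, has length at most $C(Q)A^{C(d)}$. Adding $\sigma_j$ changes the steps by a bounded amount, so Assumption C holds. □

For the standard torus and analytic data this result goes back to [Bo3].

*3.2. Frequencies for which the abstract theorem fails.* Theorem 2.3 applies to every sequence on $\mathbb Z^d$ with $\kappa<d$. It also applies to $|j|^2+1$ and to $\sqrt{|j|^2+1}$ for $d\ge2$. With $\omega^0(\xi)=\xi$, $s_0=r_0=1$ and $s=2$, the resulting Hamiltonians satisfy Assumptions A–F and the smallness condition (2.19) of [Y], with arbitrarily small $\epsilon$. They violate the conclusion of [Y, Theorem 2.1].

The wave frequencies have an infinite $2$-chain along a coordinate axis, even for $m_j=j$. So Theorem 2.2 applies to them in every dimension. This does not conflict with results on the semilinear wave equation, whose perturbation is smoothing.

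Growing gaps, on the other hand, are not required. Take $D=0$, $\mathcal J=\{1,2,\dots\}$, $\Omega_1=1$ and $\Omega_{j+1}-\Omega_j=2^{v/2}$, where $2^v$ is the largest power of $2$ dividing $j$. Then $\Omega_j\asymp j$ and half of the gaps equal $1$, yet Assumption C holds.

## 4. The linearized equation

*4.1. Norms.* Put $b=n+D$. Let $V(\varphi;\xi)$ be a function on $\mathbb T^n\times\mathcal O'$, $\mathcal O'\subset\mathcal O$, with values in $\mathbb R^k$, in $\ell^p$, or in the operators on $\ell^p$. Its *lift* to $\mathbb T^b$ is $V$, $\mathcal T_aV$ or $\mathcal T_aV\mathcal T_{-a}$, respectively.

Let $|V|_s$ be the least bound for the derivatives of order $\le s$ of the lift and for their Lipschitz constants in $\xi$. Let $\Gamma_N$ truncate the Fourier series of the lift at order $N$. We say that $V$ has *degree* $\le N$ if $\Gamma_NV=V$. Then
$$|\Gamma_NV|_s\lesssim N^{s+b}|V|_0,\qquad |(1-\Gamma_N)V|_1\lesssim N^{b+1-s}|V|_s\quad(s>b+1).\tag{4.1}$$

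*4.2. Symplectic change of variables.* The unknown is $u=(\theta,g,\zeta):\mathbb T^n\to\mathbb R^n\times\mathbb R\times\ell^p$, with norm $\|u\|_s=|\theta|_s+|g|_s+|\Omega\zeta|_s$. For small $u$ define $\Phi_u(\varphi,I,v)=(x,y,z)$ by
$$x=\varphi+\theta,\qquad z=v+\zeta,\qquad (1+\partial\theta)^Ty=I+\partial g-\langle i(v+\zeta/2),\partial\zeta\rangle .$$
The form $\lambda=(y,dx)+\frac12\langle iz,dz\rangle$ satisfies
$$\Phi_u^*\lambda=\lambda+d\Sigma,\qquad \Sigma=g+\tfrac12\langle i\zeta,v\rangle,\tag{4.2}$$
so $\Phi_u$ is symplectic. Expand in $(I,v)$:
$$H\circ\Phi_u=K^0+(K^1,I)+\langle K^2,v\rangle+\tfrac12(K^{11}I,I)+\langle K^{21}I,v\rangle+\tfrac12\langle(\Omega+B)v,v\rangle+\cdots .$$
The torus $\Phi_u(\cdot,0,0)$ is invariant with frequency $\omega$ if
$$\mathcal F(u,\omega):=(\partial K^0,\ K^1-\omega,\ K^2)=0 .$$

**Lemma 4.1.** *Let $2\le s_1\le S-4$, let $\|u\|_{s_1}$ and $\|u'\|_{s_1}$ be small, and let $u$ have degree $\le r$. Then*
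$$|B|_{s_1-1}\lesssim\epsilon,\qquad |B(u')-B(u)|_0\lesssim\|u'-u\|_1,$$
$$|\mathcal F|_{S-4}+|K^{11}|_{S-4}+|K^{21}|_{S-4}+|B|_{S-4}\lesssim r^S .$$
*The first order Taylor remainder of $\mathcal F$ between $u$ and $u'$ is $O(\|u'-u\|_2^2)$ in $|\cdot|_0$.*

*Proof.* The lifts of these functions are obtained by composing $\tilde R$, its first two derivatives and explicit smooth maps with the $2$-jet of the lift of $(\theta,g,\Omega\zeta)$. Since $\Phi_u$ is affine in $(I,v)$, only $R$ contributes to $B$, and $B$ involves only the $1$-jet. Apply the chain rule, Taylor's formula and Bernstein's inequality $\|u\|_{2+t}\lesssim r^t\|u\|_2$. □

*4.3. Derivation of the homological equations.* Given $W=(W^0,W^1,W^2):\mathbb T^n\to\mathbb R\times\mathbb R^n\times\ell^p$, define a variation $\dot u$ by
$$\dot\theta=(1+\partial\theta)W^1,\quad \dot\zeta=W^2+(W^1,\partial)\zeta,\quad \dot g=W^0+(W^1,\partial g)+\tfrac12\langle i\zeta,W^2\rangle.\tag{4.3}$$
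Write $\dot\Phi_u=D\Phi_u\,X$. The $\varphi$ and $v$ components of $X$ are $W^1$ and $W^2$. Differentiating (4.2) and using Cartan's formula, we find that $X$ has the Hamiltonian
$$(\lambda+d\Sigma)(X)-\dot\Sigma=(W^1,I)+\langle iv,W^2\rangle-W^0 .$$
Therefore
$$\begin{aligned}
\dot K^0&=(W^1,\partial K^0)+(K^1,\partial W^0)+\langle K^2,W^2\rangle,\\
\dot K^1&=(W^1,\partial)K^1-(K^1,\partial)W^1+K^{11}\partial W^0+(K^{21})^TW^2,\\
\dot K^2&=(W^1,\partial)K^2+i(K^1,\partial)W^2+(\Omega+B)W^2+K^{21}\partial W^0 .
\end{aligned}\tag{4.4}$$
Let $[\cdot]$ denote the mean, and put $V_\flat=\Gamma_{r^{4/3}}V$. We truncate and omit the terms that are bilinear in $\mathcal F$ and $W$. Newton's equation for $(\dot u,\dot\omega)$ then becomes triangular:
$$\partial_\omega W^0=-(K^0-[K^0])_\flat,\tag{4.5}$$
$$\mathcal LW^2:=(i\partial_\omega+\Omega+B)W^2=-K^2_\flat-K^{21}_\flat\partial W^0,\tag{4.6}$$
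$$\dot\omega+\partial_\omega W^1=(K^1-\omega)_\flat+K^{11}_\flat\partial W^0+(K^{21}_\flat)^TW^2.\tag{4.7}$$

## 5. Solution of (4.6)

*5.1. Non-resonance conditions.* Put $N_\mu=N_0^{(3/2)^\mu}$ and $\eta_\mu=N_\mu^{-\tau}$. The constants are chosen in the following order.

The exponents $C_1,C_2$ come from Lemmas 5.1 and 5.2, and depend only on $n,d,D,\kappa,C_0$. Next take integers $q,s$ with
$$\chi:=(3/2)^q\ge C_2+4,\qquad \tau:=\chi(n+2)+C_1,\qquad s>3\chi\tau,$$
and put $s_1=s+b+l+2$. The symbol $C_*$ denotes exponents depending only on these numbers and on $p$. Then $\beta>\chi\tau$ is a large integer, $S=6\beta$, and finally $N_0$ is large.

We complexify $\mathcal L$, using the Fourier coefficients of $W_j$ and $\bar W_j$ as coordinates. They are indexed by *sites* $(k,j,\sigma)$, $\sigma=\pm1$, and the *position* of a site is $(k,\sigma m_j)\in\mathbb Z^b$. Let $\|\cdot\|$ be the unweighted $\ell^2$ norm. Then $\mathcal L=\mathcal L(0)$, where
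$$\mathcal L(\vartheta)=\mathrm{diag}\big(\Omega_j-\sigma((k,\omega)+\vartheta)\big)+B$$
is self-adjoint. Write $B=\sum_{\ell\in\mathbb Z^b}B_\ell$, where $B_\ell$ shifts positions by $\ell$. A symmetric operator bounded on $\ell^p$ has no larger norm on $\ell^0$, by duality and interpolation.

Throughout this section $|\omega-\xi|_0$ is small and $|B|_{s_1-1}\lesssim N_0^{-\beta}$. Hence
$$\sum_\ell\langle\ell\rangle^s\|B_\ell\|\lesssim N_0^{-\beta}.\tag{5.1}$$

Let $\mathcal L_{\mathbf x,r}(\vartheta)$ be the compression of $\mathcal L(\vartheta)$ to the positions in the cube of centre $\mathbf x$ and radius $r$. It is bounded below and has discrete spectrum. We write $\mathrm{gap}$ for the distance from $0$ to the spectrum.

For $\gamma\in\{1,2\}$, call $(\omega,B)$ *$\gamma$-good at scale $\mu$* if the following hold, with $r=N_\mu$ and $N=N_{\mu+1}$:

* **(G1)** $|(k,\omega)|\ge\gamma N^{-n-1}$ for $0<|k|\le N$;
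* **(G2)** $\mathrm{gap}\,\mathcal L_{0,N}(0)\ge\gamma\eta_\mu$;
* **(G3)** for each $m\in\mathbb Z^D$, $\ \mathrm{Meas}\{|\vartheta|\le r^2:\mathrm{gap}\,\mathcal L_{(0,m),r}(\vartheta)<2\gamma\eta_\mu\}\le r^{C_1}\eta_\mu$.

**Lemma 5.1.** *For a suitable $C_1$, the parameters at which $(\omega,B)$ is not $2$-good at scale $\mu$ have measure $\lesssim N_\mu^{-1}$.*

*Proof.* The map $\xi\mapsto\omega$ is bi-Lipschitz, so we use $\omega$ as the parameter. Condition (G1) removes measure $\lesssim N^{-1}$.

Write $(\omega,\vartheta)=(\bar\omega,\bar\vartheta)/t$ with $|\bar\omega|=1$, so that $t\asymp1$. Then
$$t\mathcal L(\vartheta)=-\mathrm{diag}\,\sigma((k,\bar\omega)+\bar\vartheta)+t(\Omega+B).$$
Here $\Omega\ge c^{-1}$, and $B$ is small in Lipschitz norm. By the min-max principle, each ordered eigenvalue of a compression of $t\mathcal L$ has difference quotients $\gtrsim1$ in $t$.

In (G2) and (G3), only the first $O(r^{2n+2d/\kappa})$ eigenvalues can be smaller than $1$. Only $O(r^{D+2d/\kappa})$ values of $m$ give any such eigenvalue. Thus, for fixed $(\bar\omega,\bar\vartheta)$, the values of $t$ at which one of these gaps is below $4\eta_\mu$ have measure $\lesssim r^{C}\eta_\mu$, with $C$ independent of $\tau$.

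Put $C_1=C+3$. Taking $\bar\vartheta=0$ settles (G2). Integrating in $\bar\vartheta$ and applying Chebyshev's inequality settles (G3). □

*5.2. Separation of resonances.* From now on $(\omega,B)$ is $1$-good at the scales $0,\dots,\nu$. Let $Z_\mu$ be the set of $\mathbf x\in\mathbb Z^b$ for which some $h$, supported within distance $N_\mu$ of $\mathbf x$, satisfies $\|\mathcal Lh\|<\eta_\mu\|h\|$. We divide $Z_\mu$ into *components* by joining points at distance $\le N_\mu^2$.

**Lemma 5.2.** *If $\mu+q\le\nu$, every component of $Z_\mu$ has diameter at most $N_{\mu+q}/2$.*

*Proof.* Write $r=N_\mu$ and $\eta=\eta_\mu$. The exponents $C$ below do not depend on $\tau$.

A set of modes connected by steps (2.1) has diameter $\le A^{C_0+1}$. In any order it is therefore an $A^{C_0+1}$-chain, and so it has at most $A^C$ elements.

We first claim that, for every $m$ and every unit interval $I$,
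$$\mathrm{Meas}\{\vartheta\in I:\mathrm{gap}\,\mathcal L_{(0,m),r}(\vartheta)<2\eta\}\le r^C\eta.\tag{5.2}$$
For $|\vartheta|\le r^2$ this is (G3). Suppose $\vartheta>r^2$; the other sign is symmetric. The block $\sigma=-1$ is then at least $1$. Its Schur complement
$$\mathcal L_{++}(\vartheta)-B_{+-}\mathcal L_{--}(\vartheta)^{-1}B_{-+}$$
has $\vartheta$-derivative $\le-1/2$. It has an eigenvalue in $[-8\eta,8\eta]$ whenever $\vartheta$ belongs to the set in (5.2).

The ordered eigenvalues of the Schur complement lie within $1$ of the ordered numbers $\Omega_j-(k,\omega)-\vartheta$. By Assumption C, at most $r^C$ of them can be that small for some $\vartheta\in I$. This proves (5.2).

The gap is $1$-Lipschitz in $\vartheta$. Hence the part of $I$ where it is below $\eta$ is covered by $r^C$ intervals of length $\eta$.

Now take a chain of distinct points $(k,m)\in Z_\mu$ with steps $\le r^2$. Within distance $r$ of each point there is a site with diagonal entry of modulus $\le1$. Its pair $(j,\sigma)$ satisfies
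$$|\sigma\Omega_j-(k,\omega)|+|\sigma m_j-m|\lesssim r.$$
Consecutive pairs of equal sign satisfy (2.1) with $A\lesssim r^2$. If the signs differ, both frequencies are $\lesssim r^2$, and there are at most $r^C$ such modes. So at most $r^C$ pairs $(j,\sigma)$ occur along the whole chain.

Translation in $k$ gives $\mathrm{gap}\,\mathcal L_{(0,m),r}((k,\omega))<\eta$ at every point of the chain. Hence the pairs $((k,\omega),m)$ lie in at most $r^{C_2}$ sets $I'\times\{m\}$ with $|I'|=\eta$.

If the chain had more than $r^{C_2}$ points, two of them would give $|(k-k',\omega)|\le\eta$ with $0<|k-k'|\le r^{C_2+2}$. This contradicts (G1) at scale $\mu+q-1$. The diameter is therefore at most $r^{C_2+2}$. □

*5.3. A weighted estimate.* Call a bounded function $w:\mathbb Z^b\to(0,\infty)$ *$r$-tempered* if
$$w(\mathbf x)\le w(\mathbf y)(1+|\mathbf x-\mathbf y|/r)^s\quad\text{for all }\mathbf x,\mathbf y.$$

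**Lemma 5.3.** *Let $\mu\le\nu$ and let $w$ be $N_\mu$-tempered. Every $h$ in the domain of $\mathcal L$ with bounded position support satisfies*
$$\|wh\|\le N_\mu^{3\tau}\big(\|w\mathcal Lh\|+\|w1_{Z_\mu}h\|\big).\tag{5.3}$$

*Proof.* For $\mu<q$ we have $N_0^{-\beta}\ll\eta_\mu$. All diagonal entries outside $Z_\mu$ then have modulus $\ge\eta_\mu/2$, and (5.3) follows from (5.1).

We pass from $\mu$ to $\mu+q$. Put $r=N_\mu$, $r'=r^\chi$ and $T=r^{3\tau}$, and let $w$ be $r'$-tempered.

Consider the components $\mathcal C$ of $Z_\mu$ that contain a point $\mathbf x_{\mathcal C}\notin Z_{\mu+q}$. Let $Z'$ be their union, and let $\psi_{\mathcal C}$ be the indicator of the $r^2/2$-neighbourhood of $\mathcal C$. These neighbourhoods are disjoint. By Lemma 5.2 each lies within $r'$ of $\mathbf x_{\mathcal C}$, so
$$\|\psi_{\mathcal C}h\|\le r'^{\tau}\big(\|\psi_{\mathcal C}\mathcal Lh\|+\|[B,\psi_{\mathcal C}]h\|\big).$$

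We have $[B_\ell,\psi_{\mathcal C}]=B_\ell(\psi_{\mathcal C}-\psi_{\mathcal C}(\cdot+\ell))$. At a given position $\mathbf y$ the last factor is non-zero for at most two components, and then $w(\mathbf x_{\mathcal C})\le(2+|\ell|/r')^sw(\mathbf y)$. If also $|\ell|\le r^2/4$, then $\mathbf y$ belongs to
$$Y=\{\mathbf y:\mathrm{dist}(\mathbf y,Z_\mu)\ge r^2/4\}.$$
Multiply by $w(\mathbf x_{\mathcal C})$ and take the $\ell^2$ sum over $\mathcal C$. By (5.1),
$$\|w1_{Z'}h\|\lesssim r'^\tau\big(\|w\mathcal Lh\|+\|w1_Yh\|+r^{-2s}\|wh\|\big).\tag{5.4}$$

To estimate the middle term, set
$$\tilde w(\mathbf x)=\sup_{\mathbf y\in Y}w(\mathbf y)(1+|\mathbf x-\mathbf y|/r)^{-s}.$$
This weight is $r$-tempered and at most $w$, and it equals $w$ on $Y$. On $Z_\mu$,
$$\frac{\tilde w}{w}\le\sup_{t\ge r^2/4}\Big(\frac{1+t/r'}{1+t/r}\Big)^s\le(5/r)^s.$$
The induction hypothesis for $\tilde w$ gives $\|w1_Yh\|\lesssim T(\|w\mathcal Lh\|+r^{-s}\|wh\|)$.

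Insert this in (5.4), and then use the induction hypothesis for $w$:
$$\|wh\|\le CT^2r'^\tau\big(\|w\mathcal Lh\|+r^{-s}\|wh\|\big)+T\|w1_{Z_{\mu+q}}h\|.$$
Since $\chi\ge4$, we have $2CT^2r'^\tau\le r'^{3\tau}\le r^s$. The term in $\|wh\|$ is absorbed, and (5.3) follows at scale $\mu+q$. □

*5.4. The approximate inverse.*

**Proposition 5.4.** *Let $r=N_\nu$ and $N=N_{\nu+1}$, and suppose $|B|_{S-4}\lesssim r^S$. For every $f$ of degree $\le N/4$ there is $W$ of degree $\le N/2$ with*
$$|\Omega W|_0\lesssim r^{C_*}|f|_0,\qquad |\mathcal LW-f|_0\lesssim r^{C_*-S/3}|f|_0 .$$

*Proof.* Call a quantity *negligible* if it is $O(r^{C_*-S/3})$. By (4.1), $B-B_\flat$ is negligible. Call an operator $X$ *local* if its norm is $O(r^{C_*})$ and $(1-\Gamma_{\alpha'N})X\Gamma_{\alpha N}$ is negligible for all fixed $0<\alpha<\alpha'<1$. Sums and products of local operators are local.

*Step 1: $G=\mathcal L_{0,N}(0)^{-1}$ is local in $\|\cdot\|$.* By (G2), $\|G\|\le r^\tau$. Let $h=Gf$, where $\|f\|=1$ and $f$ has degree $\le\alpha N$. Put $\rho=r^{4/3}$ and
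$$\mathcal A_t=\{\mathbf x:\big||\mathbf x|-\alpha'N\big|\le4t\rho\},\qquad 1\le t\le S+1 .$$
For large $r$ these annuli lie in $\{\alpha N<|\mathbf x|\le N-r\}$. On that set $\mathcal Lh=0$, and by (G2) it contains no point of $Z_\nu$.

Apply (5.3) to $1_{\mathcal A_{t+1/2}}h$ with $w=(1+\mathrm{dist}(\cdot,\mathcal A_t)/r)^{-s}$. The vector $[B_\flat,1_{\mathcal A_{t+1/2}}]h$ depends only on $1_{\mathcal A_{t+1}}h$, and it is supported at distance $\ge\rho$ from $\mathcal A_t$. As $s/3>3\tau+1$,
$$\|1_{\mathcal A_t}h\|\le r^{-1}\|1_{\mathcal A_{t+1}}h\|+\text{negligible}.$$
After $S$ steps, $1_{\mathcal A_1}h$ is negligible. So is $(1-\Gamma_{\alpha'N})h=-G\Gamma_N[B,\Gamma_{\alpha'N}]h$.

*Step 2: $G$ is local on $L^2(\mathbb T^n,\ell^p)$.* Let $\Lambda=1+\max_{|k|\le N}|(k,\omega)|$, and let $\Pi$ project onto the modes with $\Omega_j\le\Lambda$. Apart from $B$, the operator $\mathcal L_{0,N}(0)+\Lambda\Pi$ is diagonal with entries $\ge1$. Its inverse $G'$ is given by a Neumann series.

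Replacing $B$ by $B_\flat$ in this series causes a negligible error. Then only terms of order $\gtrsim N/\rho=r^{1/6}$ contribute to $(1-\Gamma_{\alpha'N})G'\Gamma_{\alpha N}$, so $G'$ is local on $L^2(\mathbb T^n,\ell^p)$. The claim now follows from
$$G=G'+\Lambda G'\Pi G,\qquad \|\Pi\|_{\ell^0\to\ell^p}\lesssim N^{p/\kappa}.$$
By the resolvent identity, the difference quotients of $G$ in $\xi$ are local as well.

*Step 3.* Take $W=\Gamma_{N/2}Gf$, which respects the real structure. Then $\mathcal LW-f=[B,\Gamma_{N/2}]Gf$. This is negligible relative to $|f|_0$, because $[B_\flat,\Gamma_{N/2}]\Gamma_{N/3}=0$. The first estimate follows from $\Omega W=\Gamma_{N/2}(f-(i\partial_\omega+B)Gf)$. In degree $\le 2N$, passing from $L^2$ norms to supremum norms costs only a factor $r^{C_*}$. □

## 6. Iterative lemma and proof of Theorem 2.1

*6.1. Iterative constants.* We use the constants of §5.1. Start from $u_0=0$, $\omega_0=\xi$ and $\mathcal O_0=\mathcal O$. Then $|\mathcal F(u_0,\omega_0)|_0\le C\epsilon$, and we define $N_0$ by $N_0^{-\beta}=C\epsilon$.

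*6.2. Iterative lemma.* *There are decreasing Borel sets $\mathcal O_\nu$, and functions $(u_\nu,\omega_\nu)$ on $\mathcal O_\nu$, such that for $\nu\ge1$:*

* *$(\nu.1)$ $u_\nu$ has degree $\le N_\nu$, and $\|u_\nu-u_{\nu-1}\|_{s_1}+|\omega_\nu-\omega_{\nu-1}|_0\le N_{\nu-1}^{-\beta/2}$;*
* *$(\nu.2)$ $e_\nu:=|\mathcal F(u_\nu,\omega_\nu)|_0\le N_\nu^{-\beta}$;*
* *$(\nu.3)$ on $\mathcal O_\nu$ the pair $(\omega_{\nu-1},B(u_{\nu-1}))$ is $2$-good at scale $\nu-1$, and $\mathrm{Meas}(\mathcal O_{\nu-1}\setminus\mathcal O_\nu)\lesssim N_{\nu-1}^{-1}$.*

*Proof.* Suppose that step $\nu\ge0$ has been reached. Put $r=N_\nu$ and $N=N_{\nu+1}$. By Lemma 4.1, the standing hypotheses of §5 hold. Lemma 5.1 provides a set $\mathcal O_{\nu+1}$ satisfying $(\nu+1.3)$.

For $\mu\le\nu$ we have
$$N_{\mu+1}|\omega_\nu-\omega_\mu|+\|B(u_\nu)-B(u_\mu)\|\lesssim N_\mu^{3/2-\beta/2}\ll\eta_\mu .$$
So on $\mathcal O_{\nu+1}$ the pair $(\omega_\nu,B(u_\nu))$ is $1$-good at all scales $\mu\le\nu$.

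Solve (4.5) by (G1), and solve (4.6) approximately by Proposition 5.4. Let $\dot\omega$ be the mean of the right side of (4.7), and solve (4.7) by (G1). Define $\dot u$ by (4.3). Its degree is at most $N/2+r^{4/3}+r\le N$, and
$$\|\dot u\|_{s_1}+|\dot\omega|_0\lesssim r^{C_*}e_\nu .$$
Put $u_{\nu+1}=u_\nu+\dot u$ and $\omega_{\nu+1}=\omega_\nu+\dot\omega$.

The new error consists of the Taylor remainder, the terms omitted from (4.4), the truncation errors and the error in (4.6). By Lemma 4.1 and (4.1), the truncation errors are $O(r^{C_*-S/3})$, and $|\mathcal F(u_\nu,\omega_\nu)|_1\lesssim r^{C_*}(e_\nu+r^{-S/3})$. Hence
$$e_{\nu+1}\lesssim r^{C_*}(e_\nu^2+r^{-S/3}).\tag{6.1}$$
The exponent $C_*$ does not depend on $\beta$ or $S$. Taking $\beta\ge2C_*+4$, and recalling that $S=6\beta$, we obtain $(\nu+1.1)$ and $(\nu+1.2)$. □

*6.3. Proof of Theorem 2.1.* Put $\mathcal O_\epsilon=\bigcap\mathcal O_\nu$. Its complement has measure $\lesssim N_0^{-1}\asymp\epsilon^{1/\beta}$. On $\mathcal O_\epsilon$ the sequence converges to a zero $(u,\omega_*)$ of $\mathcal F$ with $\|u\|_{s_1}+|\omega_*-\xi|_0\lesssim\epsilon^{1/2}$. Take $\Phi=\Phi_u(\cdot,0,0)$.

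If $R$ is smooth, (6.1) holds for the same sequence with every larger $S$, with a constant depending on $S$. Then $e_\nu$ decays faster than any power of $N_\nu$, and $u$ is smooth. □

## 7. Destruction of the tori

*7.1. Reduction to finitely many modes.* The perturbations will depend only on $x_1,x_2$ and $\omega=(\xi_1,\xi_2)$, so we may take $n=2$.

Call a smooth Hermitian matrix function $H(x)$ a *pump at $\omega$* if there is a smooth orthogonal projection $P(x)$ with
$$\partial_\omega P=i[H,P],\qquad \mathrm{Ch}(P):=\frac1{2\pi i}\int_{\mathbb T^2}\mathrm{tr}\,P[\partial_1P,\partial_2P]\,dx\ne0 .$$
Fix $\epsilon>0$. Fix also a compact set $\mathcal K\subset\mathcal O$ of vectors of irrational slope, with $\mathrm{Meas}(\mathcal O\setminus\mathcal K)<\epsilon$.

**Proposition 7.1.** *(i) For every $\sigma>0$ there is $M$ with the following property. For every real $E$ there is an $M\times M$ matrix $B(x;\omega)$ such that $E+B$ is a pump at every $\omega\in\mathcal K$. Moreover $B$ and $P$ are holomorphic for $|\mathrm{Im}\,x|<\sigma$, and there $B$ has norm and Lipschitz constant in $\omega$ at most $2\epsilon$.*

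*(ii) Suppose that Assumption C fails. For every $S$ there are finitely many modes, outside any prescribed finite set, and a matrix $B(x;\omega)$ on them with $|B|_S\le2\epsilon$, such that $\Omega+B$ is a pump at every $\omega\in\mathcal K$.*

*Proof of Theorems 2.2 and 2.3.* In either case Lemma A.1 gives $f$ such that all solutions of the finite system are unbounded for almost every $\omega\in\mathcal K$. This property survives multiplication of $f$ by a non-zero constant, so $f$ can be as small as we wish.

Fix $\varrho>0$. By compactness, for each such $\omega$ all solutions starting in $\{\|z\|_0\le\varrho\}$ leave $\{\|z\|_0\le\varrho+1\}$ within a common finite time. One time serves for all $\omega$ outside a set of measure $2\epsilon$.

Now replace $B$ and $f$ by Fejér means in $x$, and $B$ by Bernstein polynomials in $\omega$. These operations do not increase the bounds, up to an absolute factor. If the approximations are close enough, no solution stays in $\{\|z\|_0\le\varrho\}$ for these $\omega$.

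For Theorem 2.2 use (ii). Repeat the construction on disjoint sets of modes for $\varrho=1,2,\dots$. Make the $\varrho$-th perturbation of size $\le2^{-\varrho}\epsilon$ in $\|\cdot\|_{S+\varrho}$, with an exceptional set of measure $\le2^{-\varrho}$. Add these perturbations and apply the Borel–Cantelli lemma.

For Theorem 2.3 use (i), with $\sigma$ as required by Lemma A.1 and $\varrho=2$. Since $M$ does not depend on $E$, we can choose $E$ so that $2M$ modes have $|\Omega_j-E|\le\epsilon$. Their weights $\langle j\rangle^p$ are comparable.

On these modes use the Fourier coefficients
$$\begin{pmatrix}\mathrm{Re}\,\hat B_k&-\mathrm{Im}\,\hat B_k\\ \mathrm{Im}\,\hat B_k&\mathrm{Re}\,\hat B_k\end{pmatrix},\qquad\begin{pmatrix}\mathrm{Re}\,\hat f_k\\ \mathrm{Im}\,\hat f_k\end{pmatrix}.$$
The resulting matrix is unitarily equivalent to $B(x)\oplus\overline{B(-\bar x)}$, so it obeys the same bounds. Add $\mathrm{diag}(E-\Omega_j)$ to it. All Fourier coefficients are now real, which gives (1.3). If $(z',z'')$ solves the doubled system, then $z'+iz''$ solves the original one. It remains to rescale $\epsilon$. □

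*7.2. From one frequency to a square.* Let $|\cdot|$ be the supremum norm on the strip in case (i), and $|\cdot|_S$ in case (ii). Both satisfy $|XY|\lesssim|X||Y|$, independently of the size of the matrices. Put $P^\perp=1-P$.

**Lemma 7.2.** *Let $H_0(x)$ be Hermitian and $\nabla=\partial_{\omega^0}-i[H_0,\cdot]$. Let $P$ be an orthogonal projection with $\mathrm{Ch}(P)\neq0$. Let $Y_1,Y_2$ be Hermitian, with $PY_\alpha P=P^\perp Y_\alpha P^\perp=0$. Suppose that $P$, $Y_\alpha$ and their first derivatives have norm $\le\Lambda$, where $\Lambda\ge1$, and that*
$$|\nabla P|+|\partial_\alpha P+\nabla Y_\alpha|\le\Lambda/L,\qquad L\ge\Lambda^2.\tag{7.1}$$
*Then for $|\omega-\omega^0|\le1/L$ there is $H_1(x;\omega)$ such that $H_0+H_1$ is a pump at $\omega$ and $|H_1|+|\partial H_1/\partial\omega_\alpha|\lesssim\Lambda^C/L$, with $C$ absolute.*

*Proof.* Put $\delta=\omega-\omega^0$, $X=\sum\delta_\alpha[Y_\alpha,P]$ and $Q=e^XPe^{-X}$. Then $Q$ is an orthogonal projection homotopic to $P$, and $\partial Q/\partial\delta_\alpha=Y_\alpha$ at $\delta=0$.

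Let $\mathcal E=\partial_\omega Q-i[H_0,Q]$. At $\delta=0$ its value is $\nabla P$, and its first derivatives in $\delta$ are $\partial_\alpha P+\nabla Y_\alpha$. Its second derivatives are $O(\Lambda^C)$, by Leibniz's rule for $\nabla$ and $\partial_\alpha$. So $\mathcal E$ and its first derivatives in $\delta$ are $O(\Lambda^C/L)$ on the square.

Take Kato's correction $H_1=-i[\mathcal E,Q]$ (see [Ka]). Since $\mathcal E$ is off-diagonal with respect to $Q$, we have $i[H_1,Q]=\mathcal E$. □

Cover $\mathcal K$ by $O(L^2)$ squares of side $1/L$, and pick $\omega^0\in\mathcal K$ in each. We shall apply Lemma 7.2 on a separate block of modes for each square. The resulting matrices are extended to all $\omega$ by the nearest point projection onto the square, and we take their direct sum. It therefore suffices to construct one block.

*7.3. A change of gauge.* Let $\mathsf A_1,\mathsf A_2$ be constant diagonal matrices with entries in $[0,1]$, to be specified below. For each mode $j$ of the block choose $k(j)\in\mathbb Z^2$ so that $V(j)=k(j)-\mathsf A(j)$ satisfies
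$$|(\omega^0,V(j))-\Omega_j|\le\epsilon,\qquad \Big|V(j)-\frac{\Omega_j\,\omega^0}{(\omega^0,\omega^0)}\Big|\lesssim1.\tag{7.2}$$
This is possible because $(\omega^0,\mathbb Z^2)$ is dense in $\mathbb R$. By compactness, the constant depends only on $\epsilon$ and $\mathcal K$.

Regard $V_1,V_2$ as diagonal matrices, and put
$$G=\mathrm{diag}\,e^{i(k(j),x)},\qquad Y^G=GYG^{-1},\qquad D_\alpha=\partial_\alpha+i[\mathsf A_\alpha,\cdot].$$
For Hermitian $\mathsf B(x)$ take $H_0=(\omega^0,V)+\mathsf B^G$. Then $|H_0-\Omega|\le\epsilon+|\mathsf B^G|$, and
$$\partial_\alpha(Y^G)=(D_\alpha Y+i[V_\alpha,Y])^G,\qquad \nabla(Y^G)=(\nabla'Y)^G,$$
where $\nabla'=(\omega^0,D)-i[\mathsf B,\cdot]$.

We apply Lemma 7.2 to $P^G$ and $Y_\alpha=(Z_\alpha+Z_\alpha^*)^G$, where $Z_\alpha=PZ_\alpha P^\perp$. Condition (7.1) then asks for the smallness, after conjugation by $G$, of
$$\nabla'P\qquad\text{and}\qquad P(D_\alpha P)P^\perp-iPV_\alpha P^\perp+\nabla'Z_\alpha,\tag{7.3}$$
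and of their adjoints.

We have $\mathrm{Ch}(P^G)=\mathrm{Ch}(P)$. This number can be computed with $D_\alpha$ in place of $\partial_\alpha$, because the connection $\partial_\alpha+i\mathsf A_\alpha$ is flat.

Both blocks are built from the twisted shift on $\mathbb C^L$,
$$T(\psi)e_\iota=e_{\iota+1}\quad(0\le\iota<L-1),\qquad T(\psi)e_{L-1}=e^{i\psi}e_0 .$$
With $\mathsf a=\mathrm{diag}(\iota/L)$ it satisfies
$$T(\psi)=e^{i\psi/L}e^{-i\psi\mathsf a}T(0)e^{i\psi\mathsf a},\qquad \partial_\psi T+i[\mathsf a,T]=iT/L.\tag{7.4}$$

*7.4. Proof of Proposition 7.1(i).* Here all $\Omega_j$ equal $E$, and the block is $\mathbb C^L\otimes\mathbb C^L\otimes\mathbb C^2$. Let $T_\alpha=T(x_\alpha)$ and $\mathsf A_\alpha=\mathsf a$ act on the $\alpha$-th factor.

Fix a real analytic map $\mathsf p$ of degree one from $\mathbb T^2$ to the sphere of rank one projections in $\mathbb C^2$. Put
$$P=\sum_{t\in\mathbb Z^2}T_1^{t_1}T_2^{t_2}\otimes\hat{\mathsf p}_t,\qquad \mathsf B=g_0(2P-1),\qquad Z_\alpha=-\frac{PV_\alpha P^\perp}{2g_0}.$$
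By (7.4), $D_\alpha$ acts on the symbol $\mathsf p$ as $L^{-1}\partial_\alpha$. The integrated trace of an operator is $L^2$ times that of its symbol. Hence $\mathrm{Ch}(P)=\mathrm{Ch}(\mathsf p)\ne0$.

Formula (7.4) also gives $|T_\alpha^t|\le e^{2\sigma+\sigma|t|/L}$. So $|P|\lesssim1$ and $|D_\alpha P|\lesssim1/L$ for large $L$. By (7.2), $V_\alpha$ is a scalar plus a bounded matrix, and conjugation by $G$ is bounded on the strip.

Since $[\mathsf B,Z_\alpha]=2g_0Z_\alpha$, both expressions in (7.3) are $O(1/(g_0L))$. Lemma 7.2 applies with $\Lambda\asymp1/g_0$. Choose first $g_0$ small and then $L$ large. No constant depends on $E$. □

*7.5. Proof of Proposition 7.1(ii).* Only modes which are close along a chain can now be coupled strongly. We therefore replace one of the two shifts by a small divisor.

Since Assumption C fails, for every $C'$ there are arbitrarily large $A$ admitting an $A$-chain with more than $A^{C'}$ terms. Here we use that an $A$-chain is also an $A'$-chain for $A'\ge A$. Deleting a fixed finite set cuts a chain into boundedly many pieces, so the chain can be chosen to avoid that set.

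We shall take $L\asymp A^C$ with $C$ fixed. The chain then contains a segment of $2L$ modes for each of the $O(L^2)$ squares. The constants below do not depend on $A$ or $L$.

*Step 1: the block and its norms.* Group a segment into consecutive pairs, and label the pairs $0,L-1,1,L-2,\dots$. The block becomes $\mathbb C^L\otimes\mathbb C^2$, and cyclically adjacent labels are at distance $O(A)$ in the sense of (2.1). Take $T=T(x_1)$, $\mathsf A_1=\mathsf a$ and $\mathsf A_2=0$.

Put $S'=S+p/\kappa$. Dirichlet's theorem gives $k^*\in\mathbb Z^2$ with
$$0<h:=(k^*,\omega^0)\le A^{-S'-1},\qquad |k^*|\lesssim A^{S'+1}.$$
For large $A$ we have $k_2^*\ne0$. Let $\phi=(k^*,x)$. For a $2\times2$ symbol $\mathsf c(q,\phi)=\sum_t\mathsf c_t(\phi)e^{itq}$, put $\mathrm{Op}(\mathsf c)=\sum_tT^t\otimes\mathsf c_t(\phi)$. This map is a $*$-homomorphism, and
$$D_\alpha\mathrm{Op}(\mathsf c)=\mathrm{Op}(\delta_{\alpha1}L^{-1}\partial_q\mathsf c+k^*_\alpha\partial_\phi\mathsf c).$$

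Let $\Delta$ be a constant diagonal matrix and $\mathsf E$ a $2\times2$ matrix unit. Then
$$\big|(\Delta T^t\otimes\mathsf E\,e^{im\phi})^G\big|_S\lesssim\|\Delta\|\,(A\langle t\rangle)^{S'}\langle mk^*\rangle^S.\tag{7.5}$$
Indeed, this matrix has at most one non-zero entry in each row and column. It connects modes whose $\Omega_j$, $m_j$ and $k(j)$ differ by $O(A\langle t\rangle)$. By Assumption A, their weights have ratio $\lesssim(A\langle t\rangle)^{p/\kappa}$. The analogous bound holds with $S+1$ in place of $S$.

*Step 2: the projection.* Choose a smooth function $\Theta$ on $[0,2\pi]$ which equals $0$ on $[0,1]$, $\pi/2$ on $[2,4]$ and $\pi$ on $[5,2\pi]$, and is strictly increasing in between.

Let $\mathsf p(q,\phi)$ project onto $(\cos\Theta,e^{i\phi}\sin\Theta)$ for $q\le3$, and onto $(\cos\Theta,\sin\Theta)$ for $q\ge3$. This is a smooth map on $\mathbb T^2$. It has degree $\pm1$, since the band $1<q<2$ covers the sphere minus its poles once, and the rest maps into a meridian.

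Put $P=\mathrm{Op}(\mathsf p)$. As $k_2^*\ne0$, we have $\int\mathrm{tr}\,\mathrm{Op}(\mathsf c)\,dx=L\int\mathrm{tr}\,\mathsf c\,dq\,d\phi$. It follows that $\mathrm{Ch}(P)=\pm k_2^*\ne0$.

Let $\pi_+,\pi_-$ be the projections onto the first and second coordinates of $\mathbb C^2$. Choose a smooth periodic function $e(q)\in[0,1]$ which equals $1$ on $[1,2]$ and $0$ on $[4,5]$. Then $\partial_\phi\mathsf p=ie[\pi_-,\mathsf p]$. Define
$$g=g_0+h(1-e),\qquad \mathsf b=g(2\mathsf p-1)+he\,\pi_-,\qquad \mathsf B=\mathrm{Op}(\mathsf b),$$
where $g_0=A^{-(S+1)(S'+1)}$.

Only the part $g_0(2\mathsf p-1)$ of $\mathsf b$ depends on $\phi$, so (7.5) gives $|\mathsf B^G|_S\lesssim1/A$. Moreover
$$h\partial_\phi\mathsf p=i[\mathsf b,\mathsf p],\tag{7.6}$$
and hence $\nabla'P=\omega_1^0L^{-1}\mathrm{Op}(\partial_q\mathsf p)$.

*Step 3: the first order equation.* Write $V_\alpha=V_{\alpha+}\otimes\pi_++V_{\alpha-}\otimes\pi_-$. For a kernel $F(q,q',\phi)=\sum F_{tt'}(\phi)e^{itq+it'q'}$ and a constant diagonal matrix $\Delta$, put
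$$F[\Delta]=\sum T^t\Delta T^{t'}\otimes F_{tt'}(\phi).$$
Then
$$\nabla'F[\Delta]=\big(\mathcal MF+\omega^0_1L^{-1}(\partial_q+\partial_{q'})F\big)[\Delta],\qquad \mathcal MF=h\partial_\phi F-i\mathsf b(q)F+iF\mathsf b(q').$$

By (7.6),
$$(h\partial_\phi-i\mathsf b)\mathsf p=-i\mathsf p\mathsf b,\qquad h\partial_\phi\mathsf p^\perp+i\mathsf p^\perp\mathsf b=i\mathsf b\mathsf p^\perp .$$
Therefore $\mathcal M$ multiplies $\mathsf p(q)\pi_\pm\mathsf p^\perp(q')$ by $-i\lambda_\pm$, where
$$\lambda_+=g(q)+g(q'),\qquad \lambda_-=g(q)+g(q')+h(e(q)-e(q')).$$
The choice of $g$ makes both divisors at least $2g_0$. Put $F_\pm=\lambda_\pm^{-1}\mathsf p(q)\pi_\pm\mathsf p^\perp(q')$ and
$$Z_\alpha=-k^*_\alpha\,\mathrm{Op}\Big(\frac e{2g}\,\mathsf p\pi_-\mathsf p^\perp\Big)-F_+[V_{\alpha+}]-F_-[V_{\alpha-}].$$
Up to terms carrying an explicit factor $1/L$,
$$\nabla'Z_\alpha=ik_\alpha^*\mathrm{Op}(e\,\mathsf p\pi_-\mathsf p^\perp)+iPV_\alpha P^\perp,\qquad P(D_\alpha P)P^\perp=-ik_\alpha^*\mathrm{Op}(e\,\mathsf p\pi_-\mathsf p^\perp).$$
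So only the terms with the factor $1/L$ remain in (7.3).

*Step 4: bounds independent of $L$.* The matrices $V_{\alpha\pm}$ may be large, but only their differences matter. We have
$$F_+[V_{\alpha+}]+F_-[V_{\alpha-}]=F[V_{\alpha+}]+F_-[V_{\alpha-}-V_{\alpha+}],\qquad F=F_++F_-,$$
and $\|V_{\alpha-}-V_{\alpha+}\|\lesssim A$ by (7.2).

On $q=q'$ we have $\lambda_+=\lambda_-$, so $F$ vanishes there. The same is then true of $(\partial_q+\partial_{q'})F$. For a kernel vanishing on $q=q'$,
$$F[V_{\alpha+}]=\sum T^t[V_{\alpha+},T^{t'}]\otimes F_{tt'} .$$
By (7.2), $[V_{\alpha+},T^{t'}]$ is $T^{t'}$ times a constant diagonal matrix of norm $\lesssim A|t'|$.

The finitely many derivatives of the kernels that are needed in (7.5) are bounded by a power of $1/g_0$. So Lemma 7.2 applies with $\Lambda=A^C$, where $C$ depends only on $S,p,\kappa$. Taking for $L$ a sufficiently large fixed power of $A$ makes $H_1=O(1/A)$ in Lipschitz norm. For large $A$ we obtain $|B|_S\le2\epsilon$. □

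## Appendix A. A topological obstruction

**Lemma A.1.** *Let $H(x;\omega)$ be a continuous $M\times M$ matrix function which is a pump at every $\omega\in\mathcal K$. For every $S$ there is $f\in C^S(\mathbb T^2,\mathbb C^M)$ such that, for almost every $\omega\in\mathcal K$, all solutions of*
$$\dot x=\omega,\qquad\dot z=i(H(x;\omega)z+f(x))\tag{A.1}$$
*are unbounded for $t\ge0$. If $H$ and the projections are holomorphic for $|\mathrm{Im}\,x|<\sigma$, where $\sigma\ge C(\mathcal O)s$, then $f$ can be taken bounded and holomorphic for $|\mathrm{Im}\,x|<s$.*

*Proof.* Take $f=\sum_k\lambda_k\gamma_ke^{i(k,x)}$, where the $\gamma_k$ are independent standard complex Gaussian vectors. Let $\lambda_k=\langle k\rangle^{-S-3}$ in the smooth case and $\lambda_k=e^{-3s|k|}$ in the analytic case. Almost surely $f$ has the required regularity. By Fubini's theorem it suffices to show that, for fixed $\omega\in\mathcal K$, a bounded solution exists with probability zero. Suppose that this probability is positive.

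*Step 1: a uniform bound.* Put $x(t,\vartheta)=(0,\vartheta)+t\omega$, $t_1=2\pi/\omega_1$ and $\alpha=\omega_2t_1$. Let $U(t,\vartheta)$ be the propagator of the homogeneous equation along this orbit, and set
$$I_m(f)(\vartheta)=\int_0^{mt_1}U(t,\vartheta)^{-1}f(x(t,\vartheta))\,dt .$$
A bounded solution bounds $I_m(f)$, uniformly in $m$, at its dense set of return points $\vartheta$. By continuity it does so at all $\vartheta$.

Each component of $I_m(f)(\vartheta)$ is a centred Gaussian variable. With positive probability these variables have a common bound, so their variances are uniformly bounded. Consequently, for every smooth $F$,
$$\sup_{m,\vartheta}|I_m(F)(\vartheta)|\lesssim\sum_k|\hat F_k|/\lambda_k.\tag{A.2}$$

*Step 2: the return map.* Choose a periodic orthonormal frame $E(\vartheta)$ of the range of $P_0=P(0,\vartheta)$. It is obtained by solving $E'=[P_0',P_0]E$ and removing the monodromy with a matrix exponential. Thus it is holomorphic in the same strip as $P$.

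The propagator preserves the range of $P$. Hence
$$\mathcal A(\vartheta)=E(\vartheta)^*U(t_1,\vartheta)^{-1}E(\vartheta+\alpha)$$
is unitary. It is a clutching function of the bundle, so $\deg\det\mathcal A=\pm\mathrm{Ch}(P)\ne0$. On vector-valued $L^2(\mathbb T)$ put
$$(Wg)(\vartheta)=\mathcal A(\vartheta)g(\vartheta+\alpha),\qquad S_m=\sum_{0\le l<m}W^l.$$

Given $g$, let $F_g(x)$ be the sum of $e^{-\pi t^2}U(t,\vartheta)E(\vartheta)g(\vartheta)$ over all $(t,\vartheta)\in\mathbb R\times\mathbb T$ with $x(t,\vartheta)=x$. The cocycle identity gives
$$U(t,\vartheta)^{-1}F_g(x(t,\vartheta))=E(\vartheta)\sum_{l\in\mathbb Z}e^{-\pi(t-lt_1)^2}(W^lg)(\vartheta).$$
So $\|I_m(F_g)-ES_mg\|\lesssim\|g\|$, uniformly in $m$.

Apply this to $g_k=e^{ik\vartheta}v$, where $v$ is a constant unit vector. The derivatives of $U$ grow polynomially in $t$, and its holomorphic extension grows at most exponentially. The Gaussian factor dominates both. Therefore (A.2) gives
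$$\sup_m\|S_mg_k\|\lesssim\langle k\rangle^{S+6},\quad\text{respectively}\quad \sup_m\|S_mg_k\|\lesssim e^{C's|k|},\tag{A.3}$$
where $C'$ depends only on $\mathcal O$.

*Step 3: a trace identity.* Let $\Pi$ project onto the Fourier modes $k\ge0$, and put
$$\mathcal D=\Pi-W\Pi W^{-1}=[\Pi,\mathcal A]\mathcal A^{-1}.$$
The matrix entries of $\mathcal D$ decay faster than any power of $|k|+|k'|$. In the analytic case they are $O(e^{-\sigma(|k|+|k'|)/2})$. Taking $\sigma>2C's$, we deduce from (A.3) that $\mathrm{tr}(S_m\mathcal DS_m^*)$ is bounded in $m$.

On the other hand, a computation in the Fourier basis gives
$$\mathrm{tr}\,\mathcal D=\frac1{2\pi i}\int\mathrm{tr}(\mathcal A'\mathcal A^{-1})\,d\vartheta=\deg\det\mathcal A\ne0 .$$
For $l\ge1$ we have $l\,\mathrm{tr}(\mathcal DW^l)=\mathrm{tr}[\Pi,W^l]=0$, since this commutator is trace class with zero diagonal. Taking adjoints gives the same for $l\le-1$. Hence $\mathrm{tr}(S_m\mathcal DS_m^*)=m\,\mathrm{tr}\,\mathcal D$, which is unbounded. This contradiction proves the lemma. □

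## References

[A-B-J] Asch, J., Bourget, O., Joye, A., On stable quantum currents. J. Math. Phys. **61** (2020).

[B-B1] Berti, M., Bolle, P., Quasi-periodic solutions with Sobolev regularity of NLS on $\mathbb T^d$ with a multiplicative potential. J. Eur. Math. Soc. **15**, 229–286 (2013).

[B-B2] Berti, M., Bolle, P., A Nash–Moser approach to KAM theory. Fields Inst. Commun. **75**, 255–284 (2015).

[B-C-P] Berti, M., Corsi, L., Procesi, M., An abstract Nash–Moser theorem and quasi-periodic solutions for NLW and NLS on compact Lie groups and homogeneous manifolds. Commun. Math. Phys. **334** (2015); arXiv:1311.6943.

[B-M] Berti, M., Maspero, A., Long time dynamics of Schrödinger and wave equations on flat tori. J. Differential Equations **267** (2019); arXiv:1811.06714.

[Bo1] Bourgain, J., On Melnikov's persistency problem. Math. Res. Lett. **4**, 445–458 (1997).

[Bo2] Bourgain, J., Quasi-periodic solutions of Hamiltonian perturbations of 2D linear Schrödinger equations. Ann. Math. **148**, 363–439 (1998).

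[Bo3] Bourgain, J., *Green's Function Estimates for Lattice Schrödinger Operators and Applications.* Princeton University Press (2005).

[C-M-C] Crowley, P. J. D., Martin, I., Chandran, A., Topological classification of quasi-periodically driven quantum systems. arXiv:1808.07884.

[E-K] Eliasson, L. H., Kuksin, S. B., KAM for the nonlinear Schrödinger equation. Ann. Math. **172**, 371–435 (2010).

[F] Frączek, K., On cocycles with values in the group SU(2). Monatsh. Math. **131** (2000).

[Ka] Kato, T., On the adiabatic theorem of quantum mechanics. J. Phys. Soc. Japan **5**, 435–439 (1950).

[K] Kuksin, S. B., *Nearly Integrable Infinite-Dimensional Hamiltonian Systems.* Lecture Notes in Math. 1556, Springer (1993).

[M-R-H] Martin, I., Refael, G., Halperin, B., Topological frequency conversion in strongly driven quantum systems. arXiv:1612.02143.

[P] Pöschel, J., A KAM-theorem for some nonlinear partial differential equations. Ann. Scuola Norm. Sup. Pisa **23**, 119–148 (1996).

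[T] Thouless, D. J., Quantization of particle transport. Phys. Rev. B **27**, 6083–6087 (1983).

[Y] Yuan, X., A KAM theorem with applications to partial equations of higher dimension. arXiv:math/0606459 (2006).
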